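# Near-Optimal Deterministic Byzantine Broadcast with a Dishonest Majority

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the communication needed for deterministic Byzantine broadcast among $n$ parties, up to $t$ of them corrupt, when digital signatures are available. For a dishonest majority, the known bounds date from the 1980s: Dolev and Strong use $O(n^3)$ signatures, while Dolev and Reischuk prove a lower bound of $\Omega(n^2)$. We show that the lower bound has the right exponent. Our protocols use ordinary signatures only.

- **Any Number of Corruptions:** For every $t<n$, broadcast is possible with $n^2\,\mathrm{polylog}(n)$ signatures and further bits, in $n\,\mathrm{polylog}(n)$ rounds.
- **A Constant Fraction of Honest Parties:** For $t\le(1-\varepsilon)n$, broadcast is possible with $O(n^2\log(2/\varepsilon)/\varepsilon)$ signatures in at most $n$ rounds. For constant $\varepsilon$ this matches the lower bound.
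- **Agreement at Optimal Resilience:** For every $t<n/2$, binary Byzantine agreement is possible with $O(n^2)$ signatures, without threshold signatures.

The protocols adapt the disperser-based construction and the erasure decoder that Li and Mao developed for codes in the high-noise regime.

## 1 Introduction

Byzantine broadcast [PSL80] is a basic primitive of distributed computing and cryptography. One of $n$ parties, the sender, holds a value, and up to $t$ parties may deviate arbitrarily from the protocol. All honest parties must output the same value, and this must be the sender's value if the sender is honest. In the related problem of *Byzantine agreement*, every party has an input, and the common output must equal the honest inputs whenever these coincide. With signatures, broadcast is solvable for all $t<n$ and agreement for all $t<n/2$.

The cost of a deterministic protocol is the worst-case total communication of the honest parties. Let $\kappa\ge\log n$ be the length of a signature. We count in *words* of $O(\kappa)$ bits, where every signature and every message takes at least one word. Dolev and Reischuk [DR85] proved that $\Omega(nt)$ words are necessary when $t<n-1$. The protocol of Dolev and Strong [DS83] uses $\Theta(n^3)$ words when $t=\Theta(n)$. Progress on this gap has depended on whether the honest parties form a majority.

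**Honest Majority.** For $t<n/3$, $O(n^2)$ bits suffice without signatures [BGP92, CW92]. Momose and Ren [MR21] obtained $O(n^2)$ words for $t<n/2$ from threshold signatures with a trusted setup. With ordinary signatures they reached $t\le(1/2-\varepsilon)n$, by forwarding certificates along an expander. This left open both the optimal resilience for agreement and the whole range $t\ge n/2$ for broadcast.

**Dishonest Majority.** Here the known savings change the problem or leave a cubic term. Multi-signatures reduce Dolev–Strong to $O(\kappa n^2+n^3)$ bits, since each message must still list its signers. For $t\le(1-\varepsilon)n$ there are randomized protocols with $n^2\,\mathrm{poly}(\kappa)$ bits. They assume a static adversary [TLP22], or a trusted setup and a weakly adaptive adversary [CPS20]. Quadratic cost is also known when amortized over many broadcasts [WMRSX23]. See [BBCL23] for lower bounds on randomized protocols. To our knowledge, no deterministic protocol for a single broadcast has achieved $o(n^3)$ communication against a dishonest majority.

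### 1.1 Our Results

We state the results for one-bit values. Broadcasting $L$ bits costs a further constant factor and $O(n^2L)$ additional bits (Lemma 3.2). Our main theorem closes the gap up to a polylogarithmic factor, with no restriction on $t$.

**Theorem 1.1.** *For all $t<n$ there is a deterministic broadcast protocol with $O(n\log^4 n)$ rounds in which the honest parties send $O(n^2\log^3 n)$ signatures and $O(n^2\log^5 n)$ further bits.*

The protocol refers to $O(\log n)$ fixed public graphs, whose existence follows by counting. With graphs constructible in deterministic polynomial time, the theorem holds with larger powers of $\log n$. The number of rounds is also near-optimal for $t=\Theta(n)$, since $t+1$ rounds are necessary when $t<n-1$ [DS83].

When a constant fraction of the parties is honest, a different protocol removes the logarithms.

**Theorem 1.2.** *For every $\varepsilon\in(0,1)$ and $t\le(1-\varepsilon)n$ there is a deterministic broadcast protocol with at most $n$ rounds in which each honest party sends $O(n\log(2/\varepsilon)/\varepsilon)$ words. For fixed $\varepsilon$ and $1\le t\le(1-\varepsilon)n$, the communication complexity of deterministic broadcast is therefore $\Theta(nt)$ words.*

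For fixed $\varepsilon$, explicit graphs give the same result with $\mathrm{polylog}(2/\varepsilon)$ in place of $\log(2/\varepsilon)$. An extension of this protocol closes the gap left for agreement in [MR21].

**Theorem 1.3.** *For all $t<n/2$ there is a deterministic protocol for binary Byzantine agreement with $O(n^2)$ words and $O(n\log n)$ rounds.*

| | Resilience | Signatures | Type | Bits |
|---|---|---|---|---|
| [DS83] | $t<n$ | ordinary | D | $\kappa n^3$ |
| [DS83] | $t<n$ | multi-signatures | D | $\kappa n^2+n^3$ |
| [MR21] | $t<n/2$ | threshold | D | $\kappa n^2$ |
| [MR21] | $t\le(1/2-\varepsilon)n$ | ordinary | D | $\kappa n^2$ |
| [TLP22] | $t\le(1-\varepsilon)n$ | ordinary | R | $\kappa^2n^2$ |
| Theorem 1.1 | $t<n$ | ordinary | D | $\kappa n^2\log^4 n$ |
| Theorem 1.2 | $t\le(1-\varepsilon)n$ | ordinary | D | $\kappa n^2$ |

*Table 1: The cost of broadcasting one bit, up to constants that may depend on $\varepsilon$. D means deterministic. R means randomized, with a static adversary.*

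### 1.2 Proof Overview

We start from the work of Li and Mao [LM24] on graph-concatenated codes, a construction going back to [ABNNR92, GI01]. Symbols sit on the right side of a bipartite graph, and each left vertex stores the symbols of its neighbors. Their decoder erases any two left vertices that are inconsistent at a common right vertex. It then needs only that the surviving vertices cover most of the right side, so the graph can be a disperser. Constant entropy loss makes the redundancy optimal up to a constant. Covering arguments need no honest majority, which makes them suitable here.

In Dolev–Strong, a party that holds $r$ signatures at time $r$ accepts, adds its own signature, and sends all of them to everybody. We make this transfer cheaper.

**Rationing Downloads.** For Theorem 1.1, a party that accepts only announces that it has done so. It becomes a *server*, and the other parties, as *clients*, download signatures from the servers. A single honest server may have to supply everything, so a corrupt client could demand everything from every server.

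To prevent this, we put the parties on the left of a disperser and attach a download allowance to each right vertex. The client signs a ticket assigning each allowance to one adjacent server. Two servers with inconsistent tickets for the same right vertex erase their claims. The honest servers therefore pay each allowance at most once.

An honest client loses nothing to these erasures, and its servers cover most of the right side. If its download stalls, constant entropy loss implies that a constant fraction of its servers has been caught cheating. It then moves to a disperser with fewer and larger allowances. Rationing responses by signed evidence is related to dispute control [BH06] and to the accusations in [WMRSX23], both of which save communication by amortization.

**Two Thresholds.** For Theorem 1.2, we run Dolev–Strong on a sparse graph. As in almost-everywhere agreement [DPPU88], most honest parties lie in one connected core. The other honest parties cannot follow the core by a majority vote. They communicate with it through a graph-concatenated copy of the signatures, which loses a few signatures in each direction. We absorb the loss by using one threshold for signing and a higher one for accepting. The core's own signatures pay for the difference.

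### Outline of the Paper

Section 2 describes the model and the dispersers. Section 3 reduces broadcast to a simpler task. Sections 4, 5 and 6 prove Theorems 1.1, 1.2 and 1.3, respectively. Section 7 lists open problems.

## 2 Preliminary

The parties are $[n]=\{1,\dots,n\}$ with $n\ge2$. Logarithms are binary, and $\ell=\lceil\log n\rceil$.

Communication proceeds in synchronous rounds over authenticated point-to-point channels. The adversary sees everything, may choose its messages after seeing the honest messages of the same round, and may corrupt parties adaptively. A party is *honest* if it is never corrupted. As in [DR85], we count what the honest parties send.

Signatures are ideal: anyone can verify and forward them, and nobody can produce an honest party's signature on a text it has not signed. With a standard unforgeable scheme, the guarantees hold against efficient adversaries except with negligible probability. Signed texts carry tags for their type and protocol instance. Malformed messages are ignored.

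**Definition 2.1.** A bipartite graph with $N$ left vertices, $M$ right vertices and left degree at most $D$ is a *$K$-disperser* if every set of at least $K$ left vertices has at least $3M/4$ neighbors. It has *loss at most $\lambda$* if $M\ge KD/\lambda$. We always take $\lambda$ to be a positive integer.

Thus $\log\lambda$ bounds the usual entropy loss. We write $\Gamma(S)$ for the set of neighbors of $S$.

**Lemma 2.2.** *For all $1\le K\le N$ there is a $K$-disperser with $D=5\lceil\log(eN/K)\rceil$ and loss at most $5$.*

*Proof.* Let $M=KD/5$ and give each left vertex $D$ independent uniform neighbors. The probability that some $K$-set has fewer than $3M/4$ neighbors is at most
$$(eN/K)^K\,2^M\,(3/4)^{KD}\le 2^{(1/5+1/5-\log(4/3))KD}<1.\qquad\square$$

For the explicit versions we use two known constructions.

**Theorem 2.3.** *The following $K$-dispersers can be constructed in deterministic time polynomial in $N$.*

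1. *[CRVW02], as used in [LM24]: for $N/K$ bounded by a constant, degree $\mathrm{polylog}(2N/K)$ and loss bounded by an absolute constant.*
2. *[TUZ07]: for all $K\le N$, degree $\mathrm{polylog}(N)$ and loss $O(\log^3N)$.*

## 3 Witness Agreement

Both broadcast protocols solve the following task.

**Definition 3.1.** Fix a publicly checkable class of strings, called *witnesses*. Each party starts with a witness or with nothing, and outputs a bit. A *witness agreement* protocol satisfies three conditions.

- *Consistency:* all honest parties output the same bit.
- *Completeness:* if some honest party starts with a witness, this bit is $1$.
- *Soundness:* an honest party that outputs $1$ holds a witness.

In our protocols, an honest party sends at most one witness to each other party.

**Lemma 3.2.** *Broadcast of one bit reduces to one witness agreement with witnesses of $O(\kappa)$ bits. Broadcast of $L$ bits reduces to two witness agreements and one all-to-all round, with witnesses and messages of $O(L+\kappa)$ bits.*

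*Proof.* For one bit, a witness is the sender's signature on $1$. The sender creates it exactly when its input is $1$.

For $L$ bits, the sender signs its value. In the first agreement, a witness is any value signed by the sender. If the result is $0$, everyone outputs a default value. Otherwise each party $p$ fixes a signed value $v_p$ that it holds and sends it to everyone. In the second agreement, a witness is a pair of distinct values signed by the sender. Party $p$ outputs the default if the result is $1$, and $v_p$ otherwise.

If two honest parties fix different values, both start the second agreement with a witness, so all honest parties output the default. If the sender is honest, the two results are $1$ and $0$, and every $v_p$ is the sender's value. $\square$

Within a witness agreement, the *endorsement* of party $j$ is its signature on a fixed text. We write $K_p\subseteq[n]$ for the set of parties whose endorsements $p$ holds. Initially $K_p=\emptyset$.

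## 4 Near-Quadratic Broadcast for Any Number of Corruptions

Call the powers of two $k\le n$ *scales*.

**Theorem 4.1.** *Suppose that for each scale $k$ we have a $k$-disperser $G_k$ with left side $[n]$, degree $D_k\le D$ and loss at most $\lambda$, where $D\ge\ell$. Then for every $t<n$, witness agreement is solvable in $O(\lambda n\ell^4)$ rounds. Apart from witnesses, the honest parties send $O(\lambda Dn^2\ell^2)$ signatures and $O(\lambda Dn^2\ell^4)$ further bits.*

Theorem 1.1 follows from Lemmas 2.2 and 3.2, with $\lambda=5$ and $D=O(\log n)$. Its explicit version follows from Theorem 2.3(2).

### Downloading Distinct Endorsements

Different servers may hold different sets, and the client cannot afford to learn these sets. The next procedure still obtains distinct new endorsements from them in parallel. It follows the halving pattern of the Even–Paz cake-cutting algorithm [EP84].

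A *unit* is a request for one endorsement, addressed to one server. A server may own several units. A unit is honest if its server is.

**Lemma 4.2.** *Let an honest client hold the set $K$ and have $m\le n$ units. Suppose the server of every honest unit $u$ holds a fixed set $K_u$ with $|K_u|\ge|K|+m$. There is a procedure with $O(\ell^2)$ rounds after which every unit has succeeded or failed, such that:*

1. *every honest unit succeeds;*
2. *the successful units deliver endorsements of distinct parties outside $K$.*

*For each unit, an honest client or server sends $O(\ell^3)$ bits and at most one signature, whatever the other side does.*

*Proof.* For an interval $I\subseteq[n]$ put $f_u(I)=|K_u\cap I|-|K\cap I|$. The client can ask whether $f_u(I)\ge b$ by sending the endpoints of $I$ and the number $b+|K\cap I|$. This costs $O(\ell)$ bits. A missing answer counts as "no".

The client recursively processes pairs $(I,U)$, where $I=(\alpha,\beta]$ is an interval and $U$ is a nonempty set of units. It maintains the invariant
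$$f_u(I)\ge|U|\quad\text{for every honest }u\in U.$$
This holds initially, with $I=[n]$ and all $m$ units. If $I$ is empty, no unit in $U$ is honest, and all of them are declared failed.

Otherwise let $b=\lceil|U|/2\rceil$. Let $Y(c)$ be the set of units in $U$ that answer that $f_u((\alpha,c])\ge b$. Set $Y(\alpha)=\emptyset$ and $Y(\beta)=U$ without asking; both are correct for honest units. Binary search with at most $\ell$ questions per unit finds $c\in I$ with
$$|Y(c-1)|<b\le|Y(c)|.$$
The search needs no monotonicity, since it keeps one endpoint of each kind.

If $U=\{u\}$, the client requests the endorsement of $c$. The unit succeeds if $c\notin K$ and the endorsement arrives. If $u$ is honest, then $u\in Y(c)\setminus Y(c-1)$ gives $f_u(\{c\})=1$. Hence $c\in K_u\setminus K$ and $u$ succeeds.

If $|U|\ge2$, choose a set $U'$ of size $b$ with
$$Y(c-1)\cap Y(c)\subseteq U'\subseteq Y(c).$$
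Process $((\alpha,c],U')$ and $((c,\beta],U\setminus U')$ in parallel. The invariant holds for the first pair because $U'\subseteq Y(c)$. An honest $u\in U\setminus U'$ lies outside $Y(c)$ or outside $Y(c-1)$. In either case $f_u((\alpha,c])\le b$, since one element changes $f_u$ by at most one. Thus $f_u((c,\beta])\ge|U|-b$, which is the invariant for the second pair.

The final intervals are disjoint, so the delivered endorsements are distinct. There are at most $\ell+1$ levels. A server therefore answers at most $\ell(\ell+1)$ questions and one request per unit, and ignores any others. $\square$

### The Protocol

Let $M_k$ be the number of right vertices of $G_k$, and put $M'_k=\lceil M_k/2\rceil$. Any $k$ left vertices have at least $M'_k$ neighbors, so
$$M'_k\le kD.\tag{1}$$
For a right vertex $z$, the *block* $B_z\subseteq[n]$ is its set of neighbors.

All clients are served in parallel. Every part of the protocol is padded to a fixed number of rounds.

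> **Algorithm 1: Witness agreement for $t<n$.** Run phases $r=0,1,\dots,t+1$.
>
> 1. A party $p$ that has not yet accepted, holds a witness, and has $|K_p|\ge r$ *accepts*. If $r=t+1$, every party stops, and outputs $1$ exactly if it has accepted.
> 2. A party that has just accepted adds its own endorsement, freezes $K_p$, and sends a witness to everyone. It is a *server* in this phase and is silent in later phases.
> 3. A party $q$ that has not accepted is a *client*. It lets $S$ be the set of parties whose first witness message to $q$ has just arrived. Its *deficit* is $\Delta=r+1-|K_q|$, updated as $K_q$ grows.
> 4. For each scale $k$, from largest to smallest, run $8\lambda$ attempts at scale $k$. Number the attempts of the phase consecutively.

> **Algorithm 2: Attempt $j$, at scale $k$, for client $q$.** The client takes part only if $\Delta>0$ and $|S|\ge k$.
>
> 1. *Tickets.* The client picks $M'_k$ vertices $z\in\Gamma(S)$. For each, it picks one $p\in S\cap B_z$ and sends $p$ a *ticket*, namely its signature on $(r,j,z,p)$. A server $p\in B_z$ that receives such a ticket becomes a *claimant* of $z$.
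> 2. *Erasure.* For $i=1,\dots,\ell$, cut each block, in increasing order, into consecutive pieces of size $2^i$; the last piece may be shorter. Each claimant of $z$ sends its ticket to its piece of $B_z$. A claimant $p$ gives up its claim if it receives $q$'s signature on $(r,j,z,p')$ with $p'\ne p$.
> 3. *Download.* For steps $s=0,\dots,2\ell$, as long as $\Delta>0$, the client does the following.
>    - It sets $m=\min(\Delta,2^s)$ and $x=\lceil m/M'_k\rceil$. It creates $x$ units per ticket, addressed to the server named on it, for a total of $W=xM'_k$.
>    - It forms $\lfloor W/m\rfloor$ disjoint groups of $m$ units and applies Lemma 4.2 to all groups in parallel. It then adds the results to $K_q$.
>    - The step is *good* if at least half of the units in some group succeed. Otherwise the client removes from $S$ every server with a failed unit in this step and ends the attempt.
>
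>    In each step, a remaining claimant of $z$ serves at most $\lceil n/M'_k\rceil$ units of $q$ for $z$. Nobody else serves these units.

### Correctness

**Lemma 4.3.** *If an honest party accepts in phase $r\le t$, then every honest party accepts by phase $r+1$.*

*Proof.* Let $q$ be an honest client in phase $r$. It receives a witness, and its set $S$ contains an honest server. Every honest server of this phase holds at least $r+1$ endorsements, because its own did not exist before it accepted.

The client signs at most one ticket for each $(r,j,z)$, so no honest server gives up a claim. Also $m\le\Delta\le n$, so the client stays within the servers' allowance and the hypothesis of Lemma 4.2 holds. Hence no honest server is ever removed from $S$.

Consider an attempt in which $q$ takes part. A good step adds at least $m/2$ endorsements. For $s\ge\ell$ we have $m=\Delta$, so each of the last $\ell+1$ steps, if good, at least halves the deficit. An attempt with only good steps therefore ends with $\Delta\le0$.

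Now consider a step that is not good. The groups contain at least $W/2$ units, so more than $W/4$ units fail. A server is named on at most $D_k$ tickets and owns at most $xD_k$ units. The number of servers removed is thus at least
$$\frac{W}{4xD_k}\ge\frac{M_k}{8D_k}\ge\frac{k}{8\lambda}.\tag{2}$$

Suppose the deficit stays positive throughout the phase. At the start of the largest scale $k$ we have $|S|\le n<2k$. Assume that $|S|<2k$ at the start of some scale $k$. If the client skips an attempt at this scale, then $|S|<k$. Otherwise, by (2), its $8\lambda$ attempts remove at least $k$ servers, and again $|S|<k$. By induction $S$ is empty after scale $1$, although it contains an honest server. So the deficit does not stay positive, and $q$ accepts in phase $r+1$. $\square$

Soundness is part of the acceptance rule. Completeness is Lemma 4.3 with $r=0$. For consistency, suppose that an honest party accepts. If it does so in phase $t+1$, one of its $t+1$ endorsements comes from an honest party that accepted earlier. So some honest party accepts in a phase $r\le t$, and Lemma 4.3 applies.

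### Communication

**Lemma 4.4.** *Fix a phase, an attempt, a client (possibly corrupt) and a right vertex $z$. The honest parties send at most $2\ell|B_z|$ tickets for $z$ during erasure, and at most one honest claimant of $z$ remains.*

*Proof.* If two honest claimants share a piece, they exchange tickets with different names and both give up. So after round $i$, each piece contains at most one honest claimant. This is also true for $i=0$, with singleton pieces. A piece in round $i$ is a union of at most two earlier pieces, so at most two honest parties send to it. Each round thus costs at most $2|B_z|$ tickets. In round $\ell$ the only piece is $B_z$. $\square$

**Lemma 4.5.** *Over the whole execution, the honest servers together send $O(\lambda Dn\ell^2)$ tickets and serve $O(\lambda Dn\ell)$ units on behalf of any one client, honest or corrupt.*

*Proof.* By Lemma 4.3, honest servers exist in at most two phases. Each phase has at most $8\lambda(\ell+1)$ attempts. Since $\sum_z|B_z|\le nD$, Lemma 4.4 bounds the tickets by $2\ell nD$ per attempt.

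The same lemma bounds the units served in one step at scale $k$ by
$$M_k\lceil n/M'_k\rceil\le2n+M_k\le2n+2kD,$$
where we used (1). The total per phase is at most
$$8\lambda(2\ell+1)\sum_k(2n+2kD)=O(\lambda Dn\ell),$$
because $\sum_kk\le2n$ and $D\ge\ell$. $\square$

Corrupt servers can keep a client busy in every phase, so clients need a separate bound. This is why the group size starts at one and doubles.

**Lemma 4.6.** *Over the whole execution, an honest client signs $O(\lambda Dn)$ tickets and creates $O(\lambda Dn\ell)$ units.*

*Proof.* Let $n_r$ be the initial size of $S$ in phase $r$. A party enters $S$ in at most one phase, so $\sum_rn_r\le n$. In phase $r$ the client uses only scales $k\le n_r$. By (1), the number of its tickets is at most
$$\sum_r8\lambda\sum_{k\le n_r}kD\le16\lambda Dn.$$
This also bounds the number of attempts in which it takes part.

A step creates $W\le m+M'_k$ units. The terms $M'_k$ sum to at most $(2\ell+1)\cdot16\lambda Dn$. A good step enlarges $K_q$ by at least $m/2$, so the values of $m$ in good steps sum to at most $2n$. Any other step ends its attempt. Either it is the first step and $m=1$, or its $m$ is at most twice that of the preceding good step. These steps contribute at most $16\lambda Dn+4n$. $\square$

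*Proof of Theorem 4.1.* Correctness was shown above. Summing Lemmas 4.5 and 4.6 over all clients gives $O(\lambda Dn^2\ell^2)$ tickets and $O(\lambda Dn^2\ell)$ units. A unit costs at most one signature and $O(\ell^3)$ bits. There are $O(n)$ phases, $O(\lambda\ell)$ attempts per phase, and $O(\ell^3)$ rounds per attempt. $\square$

## 5 Quadratic Broadcast with a Constant Fraction of Honest Parties

**Theorem 5.1.** *Let $a\ge1$ be an integer with $7a\le n-t$. Suppose we have an $a$-disperser with left side $[n]$, degree $D$ and loss at most $\lambda$. Then witness agreement is solvable in $t+3a$ rounds, and each honest party sends $O(\lambda Dn^2/a)$ words apart from witnesses.*

*Proof of Theorem 1.2.* If $n-t<7$, then $\varepsilon<7/n$ and [DS83] suffices. Otherwise take $a=\lfloor(n-t)/7\rfloor\ge\varepsilon n/14$ and apply Lemmas 2.2 and 3.2. Theorem 2.3(1) gives the explicit version.

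For fixed $\varepsilon$ and $t\ge n/2$, the total is $O(nt)$ words. For $t<n/2$, run the protocol on a committee of $2t+1$ parties that includes the sender. Each member then sends its output to everyone, and each party takes the majority. This costs $O(t^2+nt)=O(nt)$ words. The lower bound is that of [DR85]. $\square$

### The Core

We first turn the disperser into a graph on the parties, following Wigderson and Zuckerman [WZ99].

**Lemma 5.2.** *There is a graph $G$ on $[n]$, of maximum degree $d\le4\lambda Dn/a$, with an edge between any two disjoint sets of size $a$.*

*Proof.* Discard the right vertices of degree more than $4nD/M$. There are fewer than $M/4$ of them. Join two parties if they share a remaining neighbor. Two sets of size $a$ have at least $M/2$ common neighbors, so one remains. The degree is at most $4nD^2/M\le4\lambda Dn/a$. $\square$

Write $N[X]$ for the set $X$ together with its neighbors in $G$. Fix an execution, and let $H$ be its set of honest parties. The *core* $C$ is a largest connected component of $G[H]$. It appears only in the analysis.

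**Lemma 5.3.** *The core satisfies $|C|>n-t-a$ and $|[n]\setminus N[C]|<a$. The diameter of $G[C]$ is at most $2a-1$.*

*Proof.* If all components had fewer than $a$ vertices, some union of them would have size in $[a,2a)$. It would have no edge to the rest of $H$, which has more than $a$ vertices. Hence $|C|\ge a$. Neither $H\setminus C$ nor $[n]\setminus N[C]$ has an edge to $C$, so both have fewer than $a$ vertices.

Finally, a shortest path in $G[C]$ cannot have $2a+1$ vertices, since there would be no edge between its first $a$ and its last $a$ vertices. $\square$

### The Protocol

Time $\tau$ is the moment after $\tau$ rounds.

> **Algorithm 3: Witness agreement with two thresholds.** At times $\tau=0,\dots,t+3a$, party $p$ stores what it has received and applies the following rules in order.
>
> 1. If it holds a witness and $|K_p|\ge\tau$, it *endorses* by adding its own endorsement.
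> 2. If it holds a witness and $|K_p|\ge\tau+3a$, it *accepts*.
> 3. If $\tau=t+3a$, it stops, and outputs $1$ exactly if it has ever accepted.
> 4. If it has just obtained its first witness, it sends that witness to everyone. It sends each newly obtained endorsement, say of $j$, to every $q$ such that
> $$q\in N[p]\quad\text{or}\quad j\in N[p]\quad\text{or}\quad j\in N[q].$$

For fixed $p$, each of the three conditions holds for at most $n(d+1)$ pairs $(j,q)$. This gives the communication bound of Theorem 5.1.

The next two lemmas use only the following facts about witnesses. If an honest party holds one at time $\tau$, then, as long as the protocol is still running:

- **(W1)** its honest neighbors in $G$ hold one at time $\tau+1$;
- **(W2)** all honest parties hold one at time $\tau+2a$.

**Lemma 5.4.** *If an honest party accepts, then some member of the core endorses.*

*Proof.* Suppose an honest party accepts at time $\tau$ with the set $K$, so $|K|\ge\tau+3a$. If $K$ meets $C$, we are done. Otherwise $\tau+3a\le n-|C|<t+a$, so the protocol is still running at time $\tau+2a$.

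By the third forwarding condition, each $q\in C$ holds $K\cap N[q]$ at time $\tau+1$. By the first condition and the diameter bound, each $q\in C$ holds $K\cap N[C]$ at time $\tau+2a$. This set has more than $|K|-a\ge\tau+2a$ elements. By (W2), $q$ also holds a witness, so it endorses. $\square$

**Lemma 5.5.** *If some member of the core endorses, then every honest party accepts.*

*Proof.* Let $\tau$ be the first time at which a member $p_0$ of the core endorses, and let $K$ be its set just before it does so. Then $K\cap C=\emptyset$ and $|K|\ge\tau$. Thus $\tau\le n-|C|<t+a$, and the protocol is still running at time $\tau+2a$.

Take a shortest path $p_0,p_1,\dots$ in $G[C]$. We claim that at time $\tau+i$, after applying the rules, $p_i$ holds a witness and the endorsements of $K\cup\{p_0,\dots,p_i\}$. This is true for $i=0$. If it is true for $i$, then at time $\tau+i+1$ the party $p_{i+1}$ holds these at least $\tau+i+1$ endorsements. It also holds a witness by (W1), so it endorses. This proves the claim.

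By time $\tau+2a-1$, every member of $C$ therefore holds $K$ and has endorsed. By the second forwarding condition, at time $\tau+2a$ every honest party holds the endorsements of $C\cup(K\cap N[C])$. Their number exceeds
$$(n-t-a)+(\tau-a)\ge\tau+5a=(\tau+2a)+3a.$$
Every honest party also holds a witness by (W2), and so accepts. $\square$

*Proof of Theorem 5.1.* Consistency follows from Lemmas 5.4 and 5.5. Soundness is part of the acceptance rule. If an honest party starts with a witness, it endorses at time $0$ and sends the witness and its endorsement to everyone. All honest parties then endorse by time $1$, and Lemma 5.5 gives completeness. $\square$

## 6 Quadratic Agreement at Optimal Resilience

We now prove Theorem 1.3. For $n<14$, each party can broadcast its input using [DS83], after which everyone takes the majority. So assume $n\ge14$ and $t<n/2$. Put $a=\lfloor(n-t)/7\rfloor=\Omega(n)$, so that $G$ can be taken explicit and of constant degree.

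A *vote* is a signature on a fixed text, different from the one used for endorsements. A witness will be a set of votes from $t+1$ distinct parties. Such a witness is too long to send to everyone, and it cannot survive the loss of even one vote. We spread it by making every honest party *publish*, that is, send to everyone, a different vote.

We use a Karchmer–Wigderson game [KW90]. By [AKS83], the function "at least $t+1$ of $n$ bits are $1$" has an explicit monotone formula with fan-in two and depth $O(\log n)$. A party with a witness and a party without one walk down this formula. At an OR gate, the first picks a child that is true on its set of votes. At an AND gate, the second picks a child that is false on its set. After $O(\log n)$ bits and rounds they reach a vote held by the first but not the second, and the first sends it.

> **Algorithm 4: Spreading a witness.** The parties $q=1,\dots,n$ take turns, and sets of votes are frozen during each turn. A party that has already published skips its turn.
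>
> 1. If $q$ holds a witness, it signs and publishes its own vote.
> 2. Otherwise $q$ plays the game in parallel with all parties, and those holding a witness respond. If it obtains votes that it did not have, it publishes one of them.

The agreement protocol is as follows. First, every party with input $1$ signs and publishes its own vote. The parties then run Algorithm 3 with two changes. In place of sending witnesses, each party sends every new vote to its neighbors in $G$. At each time divisible by $2a$, before applying the rules, the parties pause the clock and run Algorithm 4.

**Lemma 6.1.** *If an honest party holds a witness when Algorithm 4 starts, then all honest parties hold one when it ends.*

*Proof.* Each honest party publishes at most once in the whole execution, and the votes published by honest parties have distinct signers. Indeed, an honest party's own vote does not exist before it publishes that vote. A vote published in step 2 was not previously held by the publisher, who holds all earlier honest publications.

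Under the hypothesis, every honest party has published by the end of its turn, since its game with the honest holder succeeds. Every honest party therefore ends with at least $n-t\ge t+1$ votes. $\square$

*Proof of Theorem 1.3.* Forwarding votes along $G$ gives (W1), and Lemma 6.1 gives (W2). Lemmas 5.4 and 5.5 then show that the honest outputs agree.

If all honest inputs are $1$, every honest party holds a witness and endorses at time $0$. The output is $1$ by Lemma 5.5. If all honest inputs are $0$, the first honest party to sign a vote would need $t+1$ votes of corrupt parties. So no witness ever exists, and the output is $0$.

Forwarding endorsements and votes costs $O(n^2)$ words. Algorithm 4 runs $O(n/a)=O(1)$ times, and each run takes $O(n^2)$ words and $O(n\log n)$ rounds. $\square$

## 7 Open Problems and Future Directions

### 7.1 Removing the Remaining Logarithms

For $n-t=o(n)$, our bounds are tight only up to a polylogarithmic factor. Is there a protocol with $O(n^2)$ words and $O(n)$ rounds for every $t<n$? We also do not know whether subcubic communication is compatible with exactly $t+1$ rounds.

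### 7.2 Balancing the Load

Theorem 1.2 limits what each party sends for as long as it follows the protocol. Theorem 1.1 bounds only the total over the honest parties, and a single server may send $\Omega(n^2)$ words. Can this load be balanced? A related question is whether the bound can also cover what parties send before they are adaptively corrupted.

### 7.3 Long Values

Lemma 3.2 spends $O(n^2L)$ bits on an $L$-bit value. It would be interesting to obtain $O(nL)+\kappa n^2\,\mathrm{polylog}(n)$ bits for every $t<n$, and to extend Theorem 1.3 to $\kappa$-bit inputs at the same cost.
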